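\documentclass[11pt]{article}
\usepackage{xcolor,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\definecolor{lightgray}{rgb}{.85,.85,.85}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\graybox}[1]{\begin{center}\colorbox{lightgray}{\begin{minipage}{6in}#1\end{minipage}}\end{center}}

\title{A Subexponential Sliding Scale Theorem and\\ Polynomial Hardness for the Directed Spanner Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in subexponential time, one-round proof systems for $\mathsf{NP}$ with a constant number of provers and with error polynomially small in their size. This is the statement of the Sliding Scale Conjecture, with a subexponential reduction in place of a polynomial one. We deduce that, unless $\mathsf{NP}\subseteq\mathsf{SUBEXP}$, the sparsest directed $k$-spanner of a graph with unit lengths cannot be approximated within $n^{\delta}$, for some $\delta>0$ and every $k$ above an absolute constant. The previous hardness factor, due to Elkin and Peleg~\cite{EP07}, was $2^{\log^{1-\eps}n}$.
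\end{abstract}

\section{Introduction}

A spanner is a sparse substitute for a graph in which no distance grows by more than a prescribed factor. For a directed graph $G=(V,E)$, a subgraph $H=(V,E_H)$ is a \emph{$k$-spanner} if
\[ dist_H(u,v)\le k\cdot dist_G(u,v)\qquad\text{for all }u,v\in V. \]
The notion originated in distributed computing~\cite{PS89,PU89}, and it is now a standard tool in routing and in shortest-path algorithms.

The problem {\sc Directed $k$-Spanner} asks for a $k$-spanner with the fewest edges. Dinitz and Krauthgamer~\cite{DK11} approximated it within $\tilde O(n^{2/3})$ for all $k$. Bhattacharyya and Makarychev~\cite{BM10} lowered the ratio to $\tilde O(\sqrt n)$; see also Berman et al.~\cite{BBMRY13}. Must the ratio be polynomial when $k$ is fixed? The linear program behind these algorithms has a polynomial integrality gap~\cite{DK11}. For arbitrary algorithms, Elkin and Peleg~\cite{EP07} excluded the ratio $2^{\log^{1-\eps}n}$ for $k\ge3$, assuming that $\mathsf{NP}$ has no quasi-polynomial algorithms. Their reduction gives a polynomial factor if one assumes the Projection Games Conjecture~\cite{Mos15}.

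The obstacle is a basic question about probabilistically checkable proofs. A \emph{$q$-prover game} consists of a set $\calR$ of random strings, question maps $\pi_i:\calR\to\calQ_i$ for $1\le i\le q$, an alphabet $\Sigma$, and a set of accepted tuples in $\Sigma^q$ for each $\rho\in\calR$. Its \emph{value} is the maximum, over functions $f_i:\calQ_i\to\Sigma$, of the probability that $(f_i(\pi_i(\rho)))_i$ is accepted for uniform $\rho$. Its \emph{size} is $N=\max(|\calR|,|\Sigma|)$, and it is \emph{regular} if each $\pi_i(\rho)$ is uniform in $\calQ_i$.

In its strongest form, the Sliding Scale Conjecture of Bellare, Goldwasser, Lund and Russell~\cite{BGLR93} says that it is $\mathsf{NP}$-hard to tell value $1$ from value $N^{-\delta}$, for some constants $q$ and $\delta>0$. Following~\cite{RS97,AS03}, Dinur et al.~\cite{DFKRS11} reached error $2^{-\log^{1-\eps}N}$ with a constant number of queries. Dinur, Harsha and Kindler~\cite{DHK15} reached polynomially small error with $(\log\log N)^{O(1)}$ queries. Reductions running in nearly exponential time give gaps $N^{1/(\log\log N)^{O(1)}}$ for related problems~\cite{Man17}. To our knowledge, constant $q$ and constant $\delta$ had not been obtained together even by such reductions.

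We obtain both, in subexponential time.

\begin{theorem}\label{thm:pcp}
There are absolute constants $q$ and $c>0$ with the following property. For every $\gamma\in(0,1)$, a deterministic algorithm running in time $2^{O(\nu^\gamma)}$ maps each sufficiently large graph on $\nu$ vertices to a regular $q$-prover game of size $N\ge\nu$. The value of the game is $1$ if the graph is $4$-colorable, and at most $N^{-c\gamma}$ otherwise.
\end{theorem}

Write $\mathsf{SUBEXP}=\bigcap_{\gamma>0}\mathsf{DTIME}(2^{n^\gamma})$. By Theorem~\ref{thm:pcp}, if $\mathsf{NP}\not\subseteq\mathsf{SUBEXP}$, then the gap problem of the conjecture has no polynomial time algorithm for some $\delta>0$. This assumption is far weaker than the Exponential Time Hypothesis, whose refutation was recently announced (see~\cite{MIT26}). For spanners we get the following.

\begin{theorem}\label{thm:spanner}
There is an absolute constant $k_0$ such that, if $\mathsf{NP}\not\subseteq\mathsf{SUBEXP}$, then for some $\delta>0$ and every fixed $k\ge k_0$, no polynomial time algorithm approximates {\sc Directed $k$-Spanner} within $n^\delta$. This holds for acyclic graphs with unit lengths.
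\end{theorem}

Randomized algorithms are excluded by the randomized form of the assumption.

Algebraic proof systems must eventually bind a prover to a vector in $\F^T$. The Hadamard code does this at length $|\F|^T$, and each round of composition that shortens the vector costs more queries. Our main technical contribution is a way to do it with $O(1)$ queries, length $|\F|^{O(1)}$ and error $|\F|^{-\Omega(1)}$, for $T=(\log|\F|)^{\Omega(1)}$. The prover tabulates a linear map of $\F_2^b$, where $b=O(\log|\F|)$. The polynomial Freiman--Ruzsa theorem~\cite{GGMT25} lets us check a constant number of matrix equations, up to errors whose rank is a small fraction of $b$. We design equations whose approximate solutions still satisfy exact identities in a ring of noncommutative series.

Several ingredients are borrowed. Skew polynomials enter the rank metric through Gabidulin codes~\cite{Gab85}. Our error locators follow Polishchuk and Spielman~\cite{PS94}, and our coefficient extraction resembles the univariate sumcheck~\cite{BCR19}. The additive analysis of linearity tests is due to Samorodnitsky~\cite{Sam07}. We also use the passage from monotone expanders to subspaces~\cite{DS11,DW10} and random subspace designs~\cite{GX13}. The arithmetization follows~\cite{BS08,ABSSW25}, and the graph reduction uses ideas of Behrend~\cite{Beh46}, Hesse~\cite{Hes03} and Elkin and Peleg~\cite{EP07}.

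\section{Proof of Main Results}

\subsection{Tools}

Unless stated otherwise, constants hidden by $O(\cdot)$ are absolute. We write $[A,B]=AB-BA$, and often use $\rk[A,BC]\le\rk[A,B]+\rk[A,C]$.

We need three published results. For $A\subseteq\F_2^m$, let $\mathcal E(A)$ count the solutions of $a_1+a_2=a_3+a_4$ in $A$. The first result is the polynomial Freiman--Ruzsa theorem combined with the Balog--Szemer\'edi--Gowers theorem (for which see~\cite{TV06}).

\begin{theorem}[Gowers, Green, Manners and Tao~\cite{GGMT25}]\label{thm:pfr}
If $0<\eps\le1/2$, $A\ne\varnothing$ and $\mathcal E(A)\ge\eps|A|^3$, then some coset of a subspace of size at most $|A|$ contains at least $\eps^{O(1)}|A|$ elements of $A$.
\end{theorem}

\begin{theorem}[Bourgain and Yehudayoff~\cite{BY13}]\label{thm:by}
For every large $t$ there are $O(1)$ strictly increasing partial maps $\phi_i$ from $\{0,\dots,t-1\}$ to itself such that $|\bigcup_i\phi_i(S)|\ge(1+\Omega(1))|S|$ whenever $|S|\le t/2$.
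\end{theorem}

We add the inverses of the $\phi_i$ to the family. Then $\Omega(\min(|S|,t-|S|))$ of the edges $x\to\phi_i(x)$ leave any set $S$. In the third result, a \emph{line} is an affine map $\ell:\F\to\F^m$.

\begin{theorem}[Arora and Sudan~\cite{AS03}; see also~\cite{HKSS24}]\label{thm:ldt}
There is an absolute constant $c_1\ge1$ such that the following holds for $0<\eps\le1/2$, $D\ge1$ and $|\F|\ge(mD/\eps)^{c_1}$. Let $f:\F^m\to\F$, and assign to every line $\ell$ a univariate polynomial $p_\ell$ of degree at most $D$. If $\Pr_{\ell,\tau}[p_\ell(\tau)=f(\ell(\tau))]\ge\eps$, then $f$ agrees with a polynomial of total degree at most $D$ on at least an $\eps^{c_1}$ fraction of $\F^m$.
\end{theorem}

\subsection{The matrix equations}

A \emph{system} is a list of equations
\[ \sum_j A_jU_jB_j=C \]
over $\F_2$. Each $U_j$ is one of the unknown $b\times b$ matrices, and $A_j,B_j,C$ are given matrices, padded with zeros to size $b\times b$. The system is \emph{bounded} if it has $O(1)$ terms in all. The \emph{defect} of an assignment to the unknowns is the largest rank of the difference between the two sides of an equation.

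\begin{theorem}\label{thm:rank}
There is an absolute constant $\beta>0$ such that, for every large power of four $T$, the following can be constructed in time $2^{O(T^9)}$:
\begin{itemize}
\item an integer $b\in[T,T^6]$ and a field $\F\supseteq\F_4$ with $2^{\beta b}\le|\F|\le2^b$;
\item a set $\mathcal Y$ of size at most $2^b$, with a map $Y\mapsto\bar Y\in\F^2$;
\item for every $\F$-linear $\Lambda:\F^T\to\F^2$ and $Y\in\mathcal Y$, a bounded system $\mathcal S(\Lambda,Y)$ in unknowns $\bM,\bG$. Only the given matrices depend on $\Lambda$, and only the right-hand sides depend on $Y$.
\end{itemize}
They have two properties.
\begin{enumerate}
\item[(a)] For every $x\in\F^T$ there is an $\bM$ such that, for every $\Lambda$, some $Y$ with $\bar Y=\Lambda x$ and some $\bG$ make $(\bM,\bG)$ a solution of $\mathcal S(\Lambda,Y)$.
\item[(b)] There is a function $\bM\mapsto x(\bM)\in\F^T$ such that $\bar Y=\Lambda x(\bM)$ whenever $(\bM,\bG)$ has defect at most $\beta b$ in $\mathcal S(\Lambda,Y)$.
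\end{enumerate}
\end{theorem}

The proof works with matrices over a large extension of $\F_2$. The next two claims, proved in Section~\ref{sec:claims}, let a bounded system enforce linearity over that extension. Statements like the first are studied in~\cite{KP21}.

\begin{claim}\label{cl:avg}
Let a finite group $\Gamma$ act completely reducibly on a finite vector space $V$. For every linear $M:V\to V$ there is a linear $M^*$ commuting with $\Gamma$ such that $\rk(M-M^*)\le2\,\E_{g\in\Gamma}\rk[M,g]$.
\end{claim}

\begin{claim}\label{cl:rep}
Let $t$ and $w$ be large, $T=t^2$ and $b=256wT$. In time $2^{O(w^2+T)}$ one can find a bounded system in one unknown $\bM$, and matrices $P,Q$, such that:
\begin{enumerate}
\item[(a)] for every $w\times w$ matrix $M$, some solution $\bM$ has $P\bM Q=M\otimes I_T$;
\item[(b)] if $\bM$ has defect at most $\Delta$, then $\rk(P\bM Q-M\otimes I_T)=O(\Delta)$ for some $w\times w$ matrix $M$.
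\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $K$ be the field with $T^4$ elements and let $\omega$ generate $K^*$. Put
\[ h=T^4-1,\qquad u=\lfloor h/100\rfloor,\qquad w=h\log_2|K|,\qquad b=256wT. \]
Identify $K^h$ with $\F_2^w$.

Let $\mathcal A$ be the $K$-algebra with basis $Z^cX^a$ ($a,c\in\mathbb Z$) and relation $ZX=\omega XZ$. An element has \emph{degree at most $d$} if all its exponents lie in $[-d,d]$. The algebra acts on $K^h$, with basis $(v_i)_{i\in\mathbb Z_h}$, by $Xv_i=v_{i+1}$ and $Zv_i=\omega^iv_i$. The matrices of $Z^cX^a$, for $a,c\in\mathbb Z_h$, form a basis of the $h\times h$ matrices. Hence
\begin{equation}\label{eq:inj}
\text{an element of degree at most $9u$ is determined by its matrix.}
\end{equation}
In the Fourier basis $v'_j=\sum_i\omega^{ij}v_i$ the roles are exchanged: $X$ is diagonal and $Zv'_j=v'_{j+1}$.

The numbers $e_1=T+1$ and $e_2=T^2+1$ are coprime and divide $h$. Let $W_i=Z^{h/e_i}$. Conjugation by $W_i$ multiplies $Z^cX^a$ by $\omega^{ah/e_i}$, which is $1$ exactly when $e_i\mid a$.

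Let $F_0$ be the quotient of $K[Z]$ by an irreducible polynomial of degree $2u+1$. Represent its elements by polynomials of degree at most $2u$. Let $\F$ be the extension of $F_0$ of degree $T/2$, so $\Omega(b)\le\log_2|\F|\le b$. After choosing a basis, $x\in\F^T$ is a vector $(x_a)$ over $F_0$, and $\Lambda$ is a matrix $(\Lambda_{ja})$ over $F_0$, where $0\le a<T^2/2$ and $0\le j<T$. Put
\[ R=\sum_{a,j}X^{-e_1a}\Lambda_{ja}(Z)X^{e_2j}. \]
Let $\mathcal Y$ consist of the elements $Y=\sum_{j<T}Y_j(Z)X^{e_2j}$ with polynomials $Y_j$ of degree at most $4u$. Reducing the $Y_j$ defines $\bar Y\in F_0^T=\F^2$.

Cut $\mathbb Z_h$ into at most $101$ arcs of at most $u$ elements each. Write $K=K_1\oplus\dots\oplus K_4$ for additive subgroups of size $T$. The system is as follows.

\graybox{\begin{enumerate}
\item Each of $\bM,\bG$ satisfies the system of Claim~\ref{cl:rep}.
\item Each of $P\bM Q$, $P\bG Q$ commutes, for $i=1,\dots,4$, with the block-diagonal matrix whose $T$ blocks are the scalars $\lambda\in K_i$ acting on $K^h$.
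\item The equations below hold, with $P\bM Q$ and $P\bG Q$ substituted for $M$ and $G$, and with every given matrix tensored by $I_T$.
\begin{enumerate}
\item[(i)] In both bases, every block of $M$ or $G$ indexed by two arcs at cyclic distance more than $4u$ is zero.
\item[(ii)] $W_1MW_1^{-1}=M$.
\item[(iii)] $MR-W_2GW_2^{-1}+G=Y$.
\end{enumerate}
\end{enumerate}}

We first prove (a). Take $M=\sum_ax_a(Z)X^{e_1a}$ and $Y_j=\sum_ax_a\Lambda_{ja}$. The exponents of $X$ in $MR$ are $e_1(a'-a)+e_2j$, and such an exponent is divisible by $e_2$ only if $a'=a$. So $MR-Y$ has no term whose exponent of $X$ is divisible by $e_2$. Dividing each term by a nonzero scalar gives a $G$ satisfying (iii). All exponents of $X$ are $O(T^3)$ in absolute value. Hence $M$ and $R$ have degree at most $2u$, and $G$ has degree at most $4u$, which gives (i). Equation (ii) is clear. Now Claim~\ref{cl:rep}(a) supplies $\bM$ and $\bG$, and item 2 holds because $M$ and $G$ are $K$-linear.

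We now prove (b). By Claim~\ref{cl:rep}(b), $P\bM Q$ is within rank $O(\beta b)$ of some $M\otimes I_T$. Item 2 shows that the average of $\rk[M,\lambda]$ over each $K_i$ is $O(\beta w)$. By subadditivity the same holds over $K$, and hence over $K^*$. By Claim~\ref{cl:avg} we may therefore take $M$ to be $K$-linear. Fix this $M$ as a function of $\bM$ alone, and obtain $G$ from $\bG$ in the same way. Then (i)--(iii) hold for $M,G$ up to errors of rank $O(\beta h)$ over $K$.

Let $\mathcal O\subseteq K(Z)$ be the ring of fractions whose denominators have no irreducible factor of degree above $2u$. It is invariant under $Z\mapsto\omega Z$, and reduction to $F_0$ is defined on it. Embed $\mathcal A$ in the ring of series $\sum_{a\ge a_0}f_aX^a$ with $f_a\in\mathcal O$ and $Xf(Z)=f(\omega^{-1}Z)X$. A nonzero element of $\mathcal A$ of degree at most $u$ is invertible in this ring, because its lowest coefficient is a unit of $\mathcal O$. Call such an element a \emph{locator}. Any $O(1)$ matrices of rank $O(\beta h)$ are annihilated by a common locator, on whichever side we choose. Indeed, this imposes $O(\beta h^2)$ homogeneous linear conditions on $(2u+1)^2$ coefficients, and $\beta$ is small.

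Let $A\in\{M,G\}$. Erasing the blocks in (i), in either basis, gives two matrices $A_1,A_2$ within rank $O(\beta h)$ of $A$. Modulo $h$, the exponents of $X$ in $A_1$ and those of $Z$ in $A_2$ lie in $[-6u,6u]$. Fix a locator $E_A$, depending only on $A$, with
\[ AE_A=A_1E_A=A_2E_A. \]
Both exponents of this product are restricted, so it is the matrix of an element $N_A$ of degree at most $7u$. Define the series $\hat A=N_AE_A^{-1}$. For the matrices $W_1MW_1^{-1}$ and $W_2GW_2^{-1}$, conjugate all of these choices. Their series are then $W_1\hat MW_1^{-1}$ and $W_2\hat GW_2^{-1}$.

Choose one locator $E$ that annihilates from the left the errors in (ii) and (iii), and also $A-A_1$ and $A-A_2$ for all four matrices $A$. As before, $EA$ is the matrix of an element $N'_A$ of degree at most $7u$. The elements $N'_AE_A$ and $EN_A$ have the same matrix, so they are equal by~\eqref{eq:inj}. Thus $N'_A=E\hat A$. Multiplied by $E$, equations (ii) and (iii) become exact equalities between matrices of elements of degree at most $9u$. Applying~\eqref{eq:inj} again and cancelling $E$, we obtain identities of series:
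\[ W_1\hat MW_1^{-1}=\hat M,\qquad \hat MR-Y=W_2\hat GW_2^{-1}-\hat G. \]

The first identity says that $\hat M=\sum_{a'}m_{a'}X^{e_1a'}$ with $m_{a'}\in\mathcal O$. In the second, compare the coefficients of $X^{e_2j}$ for $0\le j<T$. The right side contributes zero. On the left, $e_1(a'-a)+e_2j'=e_2j$ implies $e_1\mid j-j'$, so $j'=j$ and $a'=a$. Hence
\[ Y_j=\sum_{0\le a<T^2/2}m_a\Lambda_{ja}. \]
Let $x(\bM)$ be the reduction of $(m_a)_{0\le a<T^2/2}$ to $F_0$. It depends only on $\bM$, and $\bar Y=\Lambda x(\bM)$. If $\bM$ belongs to no assignment of defect at most $\beta b$, set $x(\bM)=0$.
\end{proof}

\subsection{Testing the equations}

A \emph{table} is a function from $\F_2^b$ to itself. The following test for $\mathcal S(\Lambda,Y)$ uses $O(1)$ tables. It reads each of them once, at a uniformly distributed point that does not depend on $Y$.

\graybox{\begin{enumerate}
\item Choose $r,r',v\in\F_2^b$ independently and uniformly. Read $f_{\bM}(r)$ and $f_{\bG}(r)$.
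\item For each term $A_jU_jB_j$ and each of the two points $p=r'$ and $p=r'+B_jv$, take two new tables $g,g'$ and check that $g(p)+g'(p+r)=f_{U_j}(r)$. Let $s_j$ be the sum of the two values $g(p)$ read for this term.
\item For each equation, check that $\sum_jA_js_j=Cv$.
\end{enumerate}}

If $(\bM,\bG)$ is a solution and every table lists the corresponding linear map, the test always accepts.

\begin{theorem}\label{thm:test}
There is an absolute constant $\beta'>0$ such that the following holds for $2^{-\beta'b}\le\eps\le1/2$. Every table $f_{\bM}$ has a list of at most $\eps^{-O(1)}$ vectors in $\F^T$ such that, whatever $\Lambda$, $Y$ and the other tables are, acceptance with probability at least $\eps$ implies $\bar Y=\Lambda x$ for a listed $x$.
\end{theorem}

A list of functions \emph{explains} $f$ at $r$ if one of them has the value $f(r)$ there. The next claim is also proved in Section~\ref{sec:claims}.

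\begin{claim}\label{cl:list}
For $0<\eps\le1/2$, every table $f$ has a list of at most $\eps^{-O(1)}$ affine maps such that, for all tables $g,g'$,
\[ \Pr_{r,p}[\,g(p)+g'(p+r)=f(r)\text{ and the list does not explain $f$ at $r$}\,]\le\eps. \]
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $q'$ be the number of tables, and apply Claim~\ref{cl:list} to each with parameter $\eps/2q'$. Every table occurs in a check of step 2, and such a check is symmetric in its three tables. So with probability at least $\eps/2$ the test accepts and every value read is explained. We can therefore fix one listed map per table so that, on an $\eps^{O(1)}$ fraction of the triples $(r,r',v)$, these maps pass all the checks.

With the maps substituted, each check says that an affine function of $(r,r',v)$ vanishes. Its linear part thus has rank $O(\log(1/\eps))$. Write $L_g$ for the linear part of the map chosen for $g$. In step 2, varying only $r'$ bounds the rank of $L_g-L_{g'}$, and varying only $r$ bounds the rank of $L_{g'}-L_{f_{U_j}}$. In step 3, varying only $v$ bounds the rank of $\sum_jA_jL_{g_j}B_j-C$, where $g_j$ is the table read at $r'+B_jv$. Hence $(L_{f_{\bM}},L_{f_{\bG}})$ has defect $O(\log(1/\eps))\le\beta b$. Theorem~\ref{thm:rank}(b) gives $\bar Y=\Lambda x(L_{f_{\bM}})$, and the list of candidates for $L_{f_{\bM}}$ depends only on $f_{\bM}$.
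\end{proof}

\subsection{Constructing the game}

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
Let $m=\lceil10/\gamma\rceil$, and let $T$ be the least power of four above $5m\lceil\nu^{1/m}\rceil$. Take $b$ and $\F$ from Theorem~\ref{thm:rank}. Choose $I\subseteq\F$ of size $\lceil\nu^{1/m}\rceil$ and place the vertices of the graph in $I^m$. Let $\Phi$ be the polynomial with individual degrees below $|I|$ that is $1$ on the edges and $0$ elsewhere on $I^{2m}$. For $z=(x,x')\in\F^{2m}$, let $\Pi(z)$ be the vector with coordinates $\Pi_i(z)=\prod_{a\in I}(z_i-a)$. Consider the identity
\begin{equation}\label{eq:id}
\Phi(z)\big((\chi(x)+\chi(x'))^3+1\big)=\psi(z,y+\Pi(z))+\psi(z,y)
\end{equation}
for polynomials $\chi$ in $m$ variables and $\psi$ in $4m$ variables.

If the graph is $4$-colorable, let $\chi$ interpolate a coloring by $\F_4$ with individual degrees below $|I|$. The left side vanishes on $I^{2m}$, so division by the $\Pi_i$ writes it as $\sum_i\Pi_i\psi_i$. Then $\psi=\sum_iy_i\psi_i(z)$ satisfies~\eqref{eq:id}, and both polynomials have degree below $T$. Conversely, \eqref{eq:id} implies $\chi(x)+\chi(x')\in\F_4^*$ on every edge. Composing $\chi$ with a linear projection of $\F$ onto $\F_4$ then gives a proper coloring.

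\graybox{\begin{enumerate}
\item Choose $z=(x,x')$ and $y$ uniformly. The four \emph{targets} are $\zeta_1=x$, $\zeta_2=x'$, $\zeta_3=(z,y+\Pi(z))$ and $\zeta_4=(z,y)$. Choose uniform \emph{anchors} $o_1=o_2\in\F^m$ and $o_3=o_4\in\F^{4m}$, and uniform distinct $\tau,\tau'\in\F$. Let $\ell_i$ be the line with $\ell_i(\tau)=o_i$ and $\ell_i(\tau')=\zeta_i$. Let $\Lambda$ map the coefficients of a polynomial $p$ of degree below $T$ to $(p(\tau),p(\tau'))$.
\item Two provers receive $o_1$ and $o_3$, respectively, and each returns an element of $\F$.
\item For each $i$, a prover receives all choices of step 1 and returns $Y^i\in\mathcal Y$. Run the test for $\mathcal S(\Lambda,Y^i)$ with a new prover for each table. Besides the point to be read, the prover for $f_{\bM}$ receives only $\ell_i$. The others receive all choices of step 1.
\item Accept if the four tests accept, the first coordinate of each $\bar Y^i$ is the answer given for $o_i$, and the second coordinates satisfy~\eqref{eq:id} as the values at the four targets.
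\end{enumerate}}

The number of provers is an absolute constant. Each $\ell_i$ is uniform and independent of $(\tau,\tau')$, so the game is regular. Its size lies between $2^b$ and $2^{O(mb)}$, and for fixed $\gamma$ it is built in time $2^{O(\nu^\gamma)}$. If the graph is $4$-colorable, the provers win by using $\chi$, $\psi$ and Theorem~\ref{thm:rank}(a) for their restrictions to lines.

Suppose that the graph is not $4$-colorable, and fix a strategy. Put $\eps=2^{-\alpha b}$, where the absolute constant $\alpha>0$ is so small that all quantities $\eps^{-O(1)}(mT)^{O(1)}$ below are less than $\eps|\F|$. For each $i$, Theorem~\ref{thm:test} attaches to every line a list of at most $L_1=\eps^{-O(1)}$ polynomials. Except with probability $4\eps$, acceptance implies that each $\bar Y^i$ equals $(p_i(\tau),p_i(\tau'))$ for some $p_i$ listed for $\ell_i$.

Let $\eta=\eps/L_1$, and let $f$ be the strategy of a prover in step 2. List the polynomials of degree below $T$ that agree with $f$ on at least an $\eta^{c_1}/2$ fraction of the points. Two of them agree on at most a $T/|\F|$ fraction, so inclusion--exclusion bounds their number by $L_2=4\eta^{-c_1}$. For every assignment $\ell\mapsto p_\ell$ of polynomials of degree below $T$,
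\begin{equation}\label{eq:expl}
\Pr_{\ell,\tau}[\,p_\ell(\tau)=f(\ell(\tau))\text{ and $f$ is not explained at }\ell(\tau)\,]<\eta.
\end{equation}
Otherwise, replace $f$ at the explained points by the $T$-th power of the first coordinate. By Theorem~\ref{thm:ldt}, a polynomial of degree below $T$ agrees with the new function on an $\eta^{c_1}$ fraction of the points. At most $T/|\F|$ of this fraction comes from explained points. So the polynomial is listed and agrees with $f$ at an unexplained point, a contradiction.

Apply~\eqref{eq:expl} to each of the $L_1$ places in the lists of the lines. Except with a further probability $4\eps$, acceptance implies that both anchors are explained, say by listed polynomials $F_1=F_2$ and $F_3=F_4$. Then $p_i(\tau)=F_i(\ell_i(\tau))$ for all $i$. Since $\tau$ is independent of $\ell_i$, except with probability $4L_1L_2T/|\F|$ this forces $p_i=F_i\circ\ell_i$ for all $i$. In that case $(\chi,\psi)=(F_1,F_3)$ satisfies~\eqref{eq:id} at the random point $(z,y)$. No pair satisfies it identically, and its degree is at most $2T^2$. So this last event has probability at most $2L_2^2T^2/|\F|$. Altogether the value is at most $10\eps=N^{-\Omega(1/m)}$.
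\end{proof}

\subsection{Constructing the spanner instance}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
By assumption, for some $\gamma>0$, $4$-colorability cannot be decided in time $2^{O(\nu^\gamma)}$. It suffices to reduce the games of Theorem~\ref{thm:pcp} to the spanner problem in time $N^{O(1)}$, with a gap that is a fixed power of $N$.

Append independent uniform symbols to the questions so that all provers have the same question set $\calQ$. This preserves the value and increases the size polynomially. So we have a regular game of size $N$ whose value is $1$ or at most $N^{-\delta_0}$, for a fixed $\delta_0\in(0,1)$. We may assume that every random string has an accepted tuple, since otherwise the value is visibly not $1$. Regard $\Sigma$ as a cyclic group.

For every prime $p$, Behrend's construction~\cite{Beh46} gives a set $D_p\subseteq\F_p$ of size $p^{1-o(1)}$ in which $d_1+\dots+d_j=jd$, for $j\le2q+1$, forces $d_1=\dots=d_j=d$. Namely, take the base $B=2^{\lceil\sqrt{\log_2p}\rceil}$ and the integers with $\lfloor\log_Bp\rfloor$ digits, each below $B/(2q+1)$. Keep those with the most frequent sum of squared digits. The sums have no carries, and a sphere is strictly convex.

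We first build a layered graph $G_0$. Take a prime $p\in[N^{2q+2},2N^{2q+2}]$. Fix a map $\xi$ from $\F_p$ to $\Xi=\calR\times\Sigma^q\times\Sigma^q$ that takes each value at most $2p/|\Xi|$ times. Layers $0$ and $2q+1$ are copies of $\F_p^2$. Each \emph{inner} layer $1,\dots,2q$ is a copy of $\F_p^2\times\calQ\times\Sigma\times\Sigma^q$. For $z\in\F_p^2$ and $d=(d',d'')\in\F_p^2$, let $(\rho,c_0,c_1)=\xi(d''-d'^2)$. Every tuple $a$ accepted for $\rho$ defines a \emph{track} of $(z,d)$. It starts at $z$, ends at $z+(2q+1)d$, and in layer $j\in\{2i-1,2i\}$ visits
\[ \big(z+jd,\ \pi_i(\rho),\ a_i,\ (a_1,\dots,a_i,0,\dots,0)+c_{j\bmod2}\big). \]
A \emph{route} is a pair $(z,d)$ with $d\in D_p^2$. The edges of $G_0$ are those of all tracks of all routes.

A path between the two ends of a route $(z,d)$ must move by $d$ at every step, by the choice of $D_p$. So all its edges come from that route. Each of its vertices then determines a prefix of answers, and each edge keeps or extends the prefix. The path is therefore a track of the route.

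Call a set of inner vertices a \emph{cover} if it contains the inner vertices of some track of every route. Put $s_0=p^2|\calQ||\Sigma|^q$ and $L=N^{\delta_0/(6\cdot2^q)}$. If the value is $1$, the vertices whose answer follows a perfect strategy form a cover of size $2qs_0$. We show that otherwise no set $S$ of at most $Ls_0$ vertices is a cover.

Let $\sigma_i(v,a)$ be the number of vertices of $S$ in layers $2i-1$ and $2i$ with question $v$ and answer $a$, divided by $p^2|\Sigma|^q$. Then $\E_v\sum_a\sigma_i(v,a)\le L$. Call $v$ \emph{overloaded} for $i$ if this sum exceeds $L^2$. For every other $v$, list the answers with $\sigma_i(v,a)\ge L^2/M_i$, where $M_i=L^{5\cdot2^{i-1}}$. There are at most $M_i$ of them. Call $\rho$ \emph{bad} if one of its questions is overloaded, or if it accepts a tuple of listed answers. By Markov's inequality, and by considering provers who give random listed answers, the fraction of bad strings is at most
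\[ q/L+M_1\cdots M_qN^{-\delta_0}\le(q+1)/L. \]

Now choose $z$ and $d$ uniformly from $\F_p^2$. Conditioned on $d''-d'^2$, the step $d$ is uniform on a parabola. Every nontrivial character of $d$ then has mean at most $p^{-1/2}$ in absolute value, by the Gauss sum. So, by Parseval's identity, two consecutive positions fall in given sets of densities $\theta,\theta'$ with probability at most $\theta\theta'+p^{-1/2}$. Fix $\rho$ and a prefix $a_1,\dots,a_i$, and sum over $c_0,c_1$. The probability that the random string is $\rho$ and both vertices of this prefix lie in $S$ is at most
\[ \frac2{|\calR|}\Big(\sigma_i(\pi_i(\rho),a_i)^2+p^{-1/2}\Big). \]
If $\rho$ is not bad, every track has a first unlisted answer $a_i$. There are at most $M_1\cdots M_{i-1}=M_i/L^5$ choices for the earlier answers. The sum of $\sigma_i^2$ over unlisted answers is at most $L^4/M_i$. Hence $S$ contains the inner vertices of a track of $(z,d)$ with probability at most
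\[ \frac{2(q+1)}L+2q\Big(\frac1L+|\Sigma|^qp^{-1/2}\Big)\le\frac{6q+2}L. \]
But $(z,d)$ is a route with probability $N^{-o(1)}$. So $S$ is not a cover.

It remains to charge for edges in place of vertices. Let $k\ge k_0=4q+1$. Take a prime $p'=N^{O(1)}$ such that $D'=D_{p'}$ has at least $|V(G_0)|+|E(G_0)|$ elements.

\graybox{\begin{enumerate}
\item Make a copy of $G_0$ for each $w\in\F_{p'}$. Split each inner vertex $x$ into $(x,w)^-$, with its incoming edges, and $(x,w)^+$, with its outgoing edges.
\item Add a \emph{toll edge} $(x,w)^-\to(x,w+e)^+$ for every $e\in D'$.
\item For each inner layer add a \emph{hub}, with edges from all $(x,w)^-$ and to all $(x,w)^+$ of that layer.
\item Attach to each copy of a vertex in layer $0$ a new path of $k-k_0$ edges leading into it.
\item For each route, each $w$ and each $e\in D'$, add a \emph{demand edge} of \emph{class} $(w,e)$. It goes from the beginning of the path attached to copy $w$ of the route's start to copy $w+2qe$ of its end.
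\end{enumerate}}

This graph is acyclic and has $n=N^{O(1)}$ vertices once $N\ge k$. Any other path between the ends of a demand edge has at least $k$ edges, with equality exactly when it avoids the hubs. For class $(w,e)$, such a path of length $k$ projects to a track of the route. By the choice of $D'$, its toll edge in layer $j$ has the form $(x,w+(j-1)e)^-\to(x,w+je)^+$. So different classes use different toll edges.

If the value is $1$, keep the edges of steps 1, 3 and 4, and all toll edges over a cover of size $2qs_0$. Every other toll edge is spanned through a hub, and every demand edge along a track. This $k$-spanner has at most $(2qs_0+O(k))p'|D'|$ edges.

If the value is at most $N^{-\delta_0}$, consider any $k$-spanner and any class. Take the vertices of $G_0$ under the spanner's toll edges of this class. Add the $2q$ inner vertices of a track for each of its demand edges of this class. The result is a cover, so the class accounts for at least $Ls_0/2q$ edges. The spanner thus has at least $Ls_0p'|D'|/2q$ edges. For large $N$ the ratio between the two cases is $\Omega(L)>n^\delta$, with $\delta>0$ independent of $k$.
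\end{proof}

\subsection{Proofs of Claims~\ref{cl:avg}, \ref{cl:rep} and \ref{cl:list}}\label{sec:claims}

\begin{proof}[Proof of Claim~\ref{cl:avg}]
For subspaces of $V\oplus V$, put $d(U,U')=2\dim(U+U')-\dim U-\dim U'$. Let $U$ be the graph of $M$, so that $d(U,gU)=2\rk[M,g]$. The function $U'\mapsto\E_g\,d(U',gU)$ is submodular and $\Gamma$-invariant. Its minimizers are closed under sums, so the largest one, $U^*$, is invariant. Therefore
\[ d(U^*,U)=\E_g\,d(U^*,gU)\le\E_g\,d(U,gU)=2\,\E_g\rk[M,g]. \]
Let $U_1$ be an invariant complement of $U_0=U^*\cap(0\oplus V)$ in $U^*$. It is the graph of an equivariant map on an invariant subspace of $V$. Extend this map by zero on an invariant complement to get $M^*$. Since $U\cap U_0=0$, we have $\dim U_0\le\dim U^*-\dim(U\cap U^*)$. Thus
\[ \dim(U\cap U_1)\ge\dim(U\cap U^*)-\dim U_0\ge\dim V-d(U^*,U), \]
and $M^*$ agrees with $M$ on a subspace of this dimension.
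\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:rep}]
We arrange that certain commutators of $\bM$ have either very small or large rank. Those of small rank are then closed under sums and products, so errors do not accumulate.

\medskip\noindent\textbf{I. Random projections.}
Let $B=256w$ and $J=2^{13}$. There are $w\times B$ matrices $P_0,\dots,P_J$ and $B\times w$ matrices $Q_0,\dots,Q_J$ such that:
\begin{enumerate}
\item[(1)] every subspace $U\subseteq\F_2^B$ of dimension at most $w/2$ has $\frac1J\sum_{j=1}^J\dim(U\cap\ker P_j)\le\frac18\dim U$, and the same holds for the transposes of the $Q_j$;
\item[(2)] the map $M^+\mapsto(P_jM^+Q_j)_{j=0}^J$ on $B\times B$ matrices is onto.
\end{enumerate}
Choose the matrices uniformly. If $1\le a=\dim U\le w/2$, then $\dim(U\cap\ker P_j)\ge e$ has probability at most $2^{ae-we}\le2^{-we/2}$. So (1) fails for $U$ with probability at most $(a+1)^J2^{-2Ba}$. There are at most $2^{Ba}$ such $U$, so (1) fails with probability $o(1)$.

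If (2) fails, then $\sum_jQ_jH_jP_j=0$ for some $w\times w$ matrices $H_j$ with $a=\sum_j\rk H_j\ge1$. Put $a'=\min(a,B)$. For given $a$, the number of tuples $(H_j)$ is at most
\[ \min\big((w+1)^{J+1}2^{2aw},\,2^{(J+1)w^2}\big)\le B^{O(1)}2^{a'B/7}. \]
For each tuple, the sum is distributed as the product of independent uniform $B\times a$ and $a\times B$ matrices. The first factor has rank at most $a'/2$ with probability at most $2^{a'-a'B/4}$. If its rank is larger, the product vanishes with probability at most $2^{-a'B/2}$. So (2) also fails with probability $o(1)$. We find these matrices, and the maps of Theorem~\ref{thm:by}, by exhaustive search.

\medskip\noindent\textbf{II. The system.}
The unknown $\bM$ acts on $\F_2^B\otimes\F_2^t\otimes\F_2^t$. From now on $P_j,Q_j$ act on the first factor, and $P=P_0$, $Q=Q_0$. Identify $\F_2^t$ with $\F_{2^t}$. Let $C_1$ be multiplication by a generator of $\F_{2^t}^*$, and let $C_2$ be the Frobenius map. Both have minimal polynomials of degree $t$.

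Fix $C\in\{C_1,C_2\}$, with minimal polynomial $\mu$. Identify the last factor with $\F_2[s]/(\mu)$, so that $C$ is multiplication by $s$. Put $y=\mu(s)$. Then $1,s,\dots,s^{t-1}$ is a basis of $\F_2[s]$ over $\F_2[y]$, and of $\F_2(s)$ over $\F_2(y)$. Extending scalars to $\F_2(y)$ thus turns our space into $\mathcal V=(\F_2(s)^B)^t$, with components indexed by $x=0,\dots,t-1$. Multiplication by $\lambda\in\F_2[s]$ has a matrix over $\F_2[y]$ whose value at $y=0$ is $I\otimes I\otimes\lambda(C)$.

Let $A_i$ be the operator that moves component $x$ to position $\phi_i(x)$, discarding it if $\phi_i(x)$ is undefined. Let $\Theta$ multiply component $x$ by $s^x$, and let $S$ be multiplication by $s$. Then $\Theta=\Theta_0+y\Theta_1$ and $S=S_0+yS_1$, where the four coefficients are matrices over $\F_2$ that act only on the last two factors. The system requires that:
\begin{itemize}
\item $P_j\bM Q_j=0$ for $1\le j\le J$;
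\item $\bM$ commutes with every $A_i$ and with the swap of the last two factors;
\item $\bM$ commutes with $\Theta_0,\Theta_1,S_0,S_1$, for both choices of $C$.
\end{itemize}
Given $M$, property (2) provides $M^+$ with $P_0M^+Q_0=M$ and $P_jM^+Q_j=0$ for $j\ge1$. Then $M^+\otimes I_T$ is a solution, which proves (a).

\medskip\noindent\textbf{III. A gap in the ranks.}
Ranks and dimensions in $\mathcal V$ are taken over $\F_2(y)$. Let $D$ be an operator on $\mathcal V$ for which $[D,\Theta]$, all $[D,A_i]$, and all $P_jDQ_j$ with $j\ge1$ have rank $O(\Delta)$. We show that
\begin{equation}\label{eq:gap}
\rk D\le wT/32\quad\Longrightarrow\quad\rk D=O(\Delta).
\end{equation}

Expand rational functions in descending powers of $s$. For a subspace $U\subseteq\mathcal V$, consider the vectors $v\in U$ whose components after $x$ vanish and which have $\deg v_x\le a$. Let $U_{x,a}\subseteq\F_2^B$ be the space of coefficients of $s^a$ in these $v_x$. Multiplication by $y^{\pm1}$ shows that $U_{x,a}$ depends only on $a$ modulo $t$. This gives $T$ \emph{cells} $(x,a)$, and
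\begin{equation}\label{eq:cells}
\dim U=\sum_{x,a}\dim_{\F_2}U_{x,a}.
\end{equation}
To see this, filter by the last nonzero component, which reduces to the case of one component. Vectors whose leading coefficients form bases of the $t$ spaces $U_{x,a}$ are independent, because the top terms of a linear combination cannot cancel. Conversely, take a basis of polynomial vectors with the least sum of degrees. Members whose degrees agree modulo $t$ have independent leading coefficients. Otherwise we could lower the degree of one by adding multiples of the others by powers of $y$.

Let $U$ be the image of $D$, and put $n(x,a)=\dim U_{x,a}$. The spaces $U+A_iU$ and $U+\Theta U$ have dimension at most $\dim U+O(\Delta)$. Since $\phi_i$ is increasing, $U_{x,a}\subseteq(U+A_iU)_{\phi_i(x),a}$. Also $U_{x,a}\subseteq(U+\Theta U)_{x,a+x}$. Form a directed graph on the cells with edges $(x,a)\to(\phi_i(x),a)$ and $(x,a)\to(x,a+x)$. By~\eqref{eq:cells},
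\begin{equation}\label{eq:drop}
\sum_{\text{edges }\kappa\to\kappa'}\max\big(n(\kappa)-n(\kappa'),0\big)=O(\Delta).
\end{equation}

Small sets expand in this graph. Suppose that $\partial$ edges leave a set $\mathcal C$ of at most $T/8$ cells. Let $r\le t/4$ be the number of residues $a$ for which $\mathcal C$ contains more than $t/2$ cells $(x,a)$. Let $\mathcal C'$ consist of all cells with these residues. Theorem~\ref{thm:by} gives $|\mathcal C\triangle\mathcal C'|=O(\partial)$. Exactly $r(t-r)\ge\frac34|\mathcal C'|$ edges of the second kind leave $\mathcal C'$, and this number is at most $\partial+2|\mathcal C\triangle\mathcal C'|$. So $|\mathcal C|=O(\partial)$.

If $\dim U\le wT/32$, every level set $\{n>\theta\}$ with $\theta\ge w/4$ has at most $T/8$ cells. Integrating over $\theta$ and using~\eqref{eq:drop} gives $\sum_\kappa\max(n(\kappa)-w/4,0)=O(\Delta)$. Hence the cells with $n>w/2$ contribute $O(\Delta)$ to~\eqref{eq:cells}. Apply (1) to the remaining cells. As $P_j(U_{x,a})\subseteq(P_jU)_{x,a}$, formula~\eqref{eq:cells} for $P_jU$ yields
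\[ \E_{1\le j\le J}\dim(U\cap\ker P_j)\le\tfrac18\rk D+O(\Delta). \]

Next, compose the dot product on $\F_2(s)^{Bt}$ with a nonzero $\F_2(y)$-linear functional on $\F_2(s)$. This is a nondegenerate symmetric form on $\mathcal V$. The operator $\Theta$ is self-adjoint, the family of the $A_i$ is closed under adjoints, and the adjoint of $Q_j$ is its transpose. So the same bound holds for the image $U'$ of $D^*$ and the kernels of the $Q_j^*$. Finally,
\[ \rk(P_jDQ_j)\ge\rk D-\dim(U\cap\ker P_j)-\dim(U'\cap\ker Q_j^*). \]
Averaging over $j$ gives $\frac34\rk D=O(\Delta)$, which proves~\eqref{eq:gap}.

\medskip\noindent\textbf{IV. From generators to the whole algebra.}
Let $\bM$ have defect at most $\Delta$, and put $D_\lambda=[\bM,\lambda]$ for $\lambda\in\F_2[s]$. Multiplication by $\lambda$ commutes with $\Theta$, $A_i$, $P_j$ and $Q_j$. Hence $[D_\lambda,\Theta]=[[\bM,\Theta],\lambda]$, likewise for $A_i$, and $P_jD_\lambda Q_j=[P_j\bM Q_j,\lambda]$. All of these have rank at most $4\Delta$, whatever $\lambda$ is. By~\eqref{eq:gap}, there is an absolute constant $c_2\ge2$ such that every $D_\lambda$ has rank either at most $c_2\Delta$ or more than $wT/32$.

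We may assume $2c_2\Delta\le wT/32$, since otherwise (b) is trivial. If $D_\lambda$ and $D_{\lambda'}$ have rank at most $c_2\Delta$, then $D_{\lambda+\lambda'}$ and $D_{\lambda\lambda'}$ have rank at most $2c_2\Delta$, and therefore at most $c_2\Delta$. These $\lambda$ thus form a ring. It contains $1$ and $s$, so it is all of $\F_2[s]$. Setting $y=0$ cannot increase a rank, so
\[ \rk[\bM,I\otimes I\otimes\lambda(C)]\le c_2\Delta\qquad\text{for all $\lambda$ and both choices of $C$.} \]

The matrices $C_1^iC_2^j$ form a group. By the linear independence of field automorphisms, they span all $t\times t$ matrices. Using the swap, we get $\rk[\bM,I\otimes g\otimes g']=O(\Delta)$ for all $g,g'$ in this group. The operators $I\otimes g\otimes g'$ span the full matrix algebra of the last two factors. So they act completely reducibly, and only the matrices $M^+\otimes I_T$ commute with all of them. By Claim~\ref{cl:avg}, $\bM$ is within rank $O(\Delta)$ of such a matrix, and $M=P_0M^+Q_0$ satisfies (b).
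\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:list}]
Start with the empty list, and let $A\subseteq\F_2^{2b}$ be the graph of $f$ over the points not yet explained. Suppose that $\mathcal E(A)>\eps^42^{3b}$. Then $|A|\ge\eps^22^b$. By Theorem~\ref{thm:pfr}, a coset of a subspace $H$ with $|H|\le2^b$ contains $\eps^{O(1)}2^b$ points of $A$. These points have distinct first coordinates, so $H_0=H\cap(0\oplus\F_2^b)$ has size at most $\eps^{-O(1)}$. The coset splits into $|H_0|$ cosets of a complement of $H_0$ in $H$, and each of these lies in the graph of an affine map. One of the maps explains $\eps^{O(1)}2^b$ new points. Add it to the list and repeat.

After at most $\eps^{-O(1)}$ rounds, $\mathcal E(A)\le\eps^42^{3b}$. Let $A',A''$ be the graphs of $g,g'$. By two applications of the Cauchy--Schwarz inequality, the number of pairs in $A\times A'$ with sum in $A''$ is at most $|A''|^{1/2}(\mathcal E(A)\mathcal E(A'))^{1/4}\le\eps2^{2b}$.
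\end{proof}

\section{Conclusion}

Unless $\mathsf{NP}\subseteq\mathsf{SUBEXP}$, games with a constant number of provers are hard to approximate within a polynomial factor. Under the same assumption, the best ratio for {\sc Directed $k$-Spanner} lies between $n^\delta$ and the $\tilde O(\sqrt n)$ of~\cite{BM10}, for every fixed $k\ge k_0$.

We have not proved the Sliding Scale Conjecture in its original form, which asks for a polynomial time reduction. In our construction $T$ is only a power of $\log|\F|$, and this is what makes the size subexponential. Our constants $q$ and $k_0$ are also large, and $\delta$ depends on the exponent $\gamma$ for which the assumption holds. Reducing the number of provers to two would give polynomial hardness for {\sc Label Cover}, and with it for directed spanners of every fixed stretch $k\ge3$.

\end{document}
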